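\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\diam}{diam}

\title{A Tits alternative and a sharp gap theorem\\ for residual finiteness growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finitely generated group of polynomial residual finiteness growth is virtually solvable or contains a nonabelian free group. We deduce that a finitely generated residually finite group is virtually nilpotent if and only if its residual finiteness growth is strictly smaller than that of $\Z\wr\Z$. The latter lies between $n/\log\log n$ and $n\log n$. In particular, polylogarithmic residual finiteness growth characterises virtually nilpotent groups, which answers a question of Bou-Rabee. We also show that $\SL_2(\mathcal O_L)$ has residual finiteness growth exactly $n^3$ whenever $\mathcal O_L$ has infinitely many units.
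\end{abstract}

\section{Introduction}

Throughout, $G$ is a finitely generated residually finite group with a fixed finite symmetric generating set, and $|g|$ denotes word length. The \emph{residual finiteness growth} $F_G(n)$ is the least $M$ such that every nontrivial element of length at most $n$ survives in some quotient of order at most $M$.

We write $f\preceq g$ if there is a $C$ with $f(n)\le Cg(Cn)$ for all large $n$, and $f\simeq g$ if $f\preceq g\preceq f$. If $H\le G$ is finitely generated, then $F_H\preceq F_G$. We call $F_G$ \emph{polynomially bounded} if $F_G\preceq n^\alpha$ for some $\alpha>0$. We put $W=\Z\wr\Z$.

Bou-Rabee \cite{B10} introduced $F_G$. For the ring of integers $\mathcal O_L$ of a number field, he proved that $F_{\SL_k(\mathcal O_L)}\preceq n^{k^2-1}$ for $k\ge2$, and that $F_{\SL_k(\mathcal O_L)}\succeq n$ for $k\ge3$. He showed that $F_G$ is at most polylogarithmic when $G$ is nilpotent. He also showed that polylogarithmic growth characterises nilpotent groups, provided that \emph{only nilpotent quotients are allowed}.

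\subsection*{The best previous results}

To my knowledge, the state of the art is as follows.

\begin{itemize}
\item \emph{Linear groups.} Finitely generated linear groups have polynomially bounded $F_G$ (Bou-Rabee--McReynolds \cite{BM15}). For $k\ge3$ one has $F_{\SL_k(\mathcal O_L)}\simeq n^{k^2-1}$ (Bou-Rabee--Kaletha \cite{BK}). If $G$ contains a nonabelian free group, then Bradford and Thom \cite{BrT} give
\begin{equation}\label{eq:free}
F_G\succeq n^{3/2}/(\log n)^{9/2+\varepsilon}\qquad\text{for every }\varepsilon>0.
\end{equation}
Better lower bounds for arithmetic groups such as $\SL_2(\mathcal O_L)$ are asked for in the survey \cite{DFP}.

\item \emph{Characterising nilpotence.} Bou-Rabee \cite[Question 2]{B11} asked whether every group with $F_G\preceq(\log n)^k$ is virtually nilpotent. This is also one half of a conjecture of Der\'e and Matthys \cite[Conjecture 1]{DM1}. It is known for linear groups \cite{BM11} and for virtually residually solvable groups \cite{B11}. The other half was proved by Der\'e, Matthys and Vandeputte \cite{DMV}: a virtually nilpotent group has $F_G\simeq(\log n)^\delta$ for an integer $\delta\ge0$.

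\item \emph{Solvable groups.} Solvable minimax groups that are not virtually nilpotent have $F_G\succeq n$ \cite{DM2}. The lamplighter groups $\F_p\wr\Z$ have $F_G\succeq n^{3/2}$ \cite{BCT}. It is known that $F_W\succeq n^{1/4}$ \cite{B11}, and estimating $F_W$ is listed as a problem in \cite{DFP}.
\end{itemize}

\subsection*{New results}

The polynomial upper bound of \cite{B10} comes from finite quotients of Lie type of bounded rank. Our first theorem is a converse. Outside the virtually solvable case, a polynomial upper bound forces such quotients to exist.

\begin{main}\label{A}
Suppose that $F_G\preceq n^\alpha$ and that $G$ is not virtually solvable. Then:
\begin{enumerate}
\item[(i)] $G$ has arbitrarily large finite quotients $Q$ with $T^k\le Q\le\Aut(T^k)$, where $T$ is a simple group of Lie type, and $k$ and the rank of $T$ are bounded in terms of $\alpha$;
\item[(ii)] $G$ contains a nonabelian free group. In particular, \eqref{eq:free} holds.
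\end{enumerate}
\end{main}

For example, $F_G$ is never polynomially bounded if $G$ is an infinite torsion group, or an amenable group that is not virtually solvable.

\begin{main}\label{B}
We have $n/\log\log n\preceq F_W\preceq n\log n$. If $F_G$ is polynomially bounded and $G$ is not virtually nilpotent, then:
\begin{enumerate}
\item[(i)] $F_G\succeq F_W$;
\item[(ii)] $F_G\succeq n^{3/2}$, unless some subgroup of $G$ maps onto $W$.
\end{enumerate}
\end{main}

Part (ii) raises the general lower bound for polycyclic and minimax groups that are not virtually nilpotent from $n$ to $n^{3/2}$. Part (i) gives a gap theorem with no restriction on the group or on its finite quotients.

\begin{maincor}\label{C}
For every finitely generated residually finite group $G$, the following are equivalent:
\begin{enumerate}
\item[(1)] $G$ is virtually nilpotent;
\item[(2)] $F_G\simeq(\log n)^\delta$ for some integer $\delta\ge0$;
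\item[(3)] $F_G(n)=o(n/\log\log n)$;
\item[(4)] $F_G\preceq F_W$ and $F_W\not\preceq F_G$.
\end{enumerate}
\end{maincor}

\begin{proof}
The implication (1)$\Rightarrow$(2) is \cite[Theorem A]{DMV}, and (2)$\Rightarrow$(3) is clear. The implications (3)$\Rightarrow$(4)$\Rightarrow$(1) follow from Theorem~\ref{B}.
\end{proof}

This answers Bou-Rabee's question and completes the proof of the Der\'e--Matthys conjecture. It also replaces the polylogarithmic threshold in that question by an almost linear one. The threshold in (4) is optimal, since $W$ is not virtually nilpotent.

Finally, a short argument in the spirit of \cite{B10,BK} settles most of the remaining cases of Bou-Rabee's theorem on $\SL_k$.

\begin{main}\label{D}
If the number field $L$ is neither $\mathbb Q$ nor imaginary quadratic, then $F_{\SL_2(\mathcal O_L)}\simeq n^3$.
\end{main}

Theorem~\ref{A} uses the classification of finite simple groups and Tits' alternative for linear groups. We do not improve the known bounds for free groups themselves. When $F_G$ is not polynomially bounded, it exceeds each polynomial along a subsequence, and we make no claim about the other values of $n$.

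\subsection*{Method}

We build elements that die in all small quotients as iterated commutators of $x,x^2,\dots,x^E$. For free groups this idea is due to Bou-Rabee and McReynolds \cite{BM11}, and the separate treatment of solvable radicals follows Thom \cite{Th}.

In a general group the difficulty is to keep such an element nontrivial. We use two devices for this. First, the hypothesis on $F_G$ itself supplies short conjugators (Lemma~\ref{short}). Second, we certify nontriviality in a \emph{smallest} monolithic quotient that has an element of order greater than $E$ (Proposition~\ref{large}). The counting in Section~\ref{sec:W} refines the pigeonhole argument of \cite[\S4]{B11}.

\section{Quoted results}

For a finite group $Q$, let $m(Q)$ be the largest order of an element. We write $N^{(s)}$ for the $s$th derived subgroup, $x^g=g^{-1}xg$, and $\varphi$ for Euler's function. The rank of a group of Lie type means the rank of the ambient algebraic group. We identify a nonabelian simple group with its group of inner automorphisms.

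\begin{enumerate}
\item[(Q1)] (Glasby \cite{Gl}.) A solvable group of order at most $M$ has derived length $O(\log\log M)$ as $M\to\infty$.

\item[(Q2)] (The restricted Burnside problem; Hall--Higman and Zelmanov, see \cite{VL}.) The order of a finite group is bounded in terms of its exponent and its number of generators.

\item[(Q3)] (Breuillard--Tointon \cite[Theorem 4.1(3)]{BT}.) If a Cayley graph of a finite group $Q$ has diameter $\gamma\ge|Q|^\varepsilon$, then a subgroup of $Q$ has a cyclic quotient of diameter at least $c_\varepsilon\gamma$, where $c_\varepsilon>0$. Such a quotient has order at most $m(Q)$. Hence every Cayley graph of $Q$ satisfies
\[
\diam Q\le C_\varepsilon\max\{|Q|^\varepsilon,m(Q)\}.
\]

\item[(Q4)] (Steinberg; see \cite[Theorem 2.5.1]{GLS}.) For each $r$ there is a $c$ with the following property. Every finite simple group $T$ of Lie type, of rank at most $r$ and characteristic $p$, embeds in $\GL_c(\overline{\F}_p)$ so that the entrywise Frobenius map $\sigma$ preserves $T$, and $T\langle\sigma\rangle$ has index at most $c$ in $\Aut T$. (Use the adjoint representation in a Chevalley basis. The index is accounted for by diagonal and graph automorphisms.)

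\item[(Q5)] (Zassenhaus, see \cite[Chapter 3]{We}; Tits \cite[Theorems 1 and 2]{Ti}.) Every subgroup $\Gamma\le\GL_d(K)$, where $K$ is a field, has a largest solvable normal subgroup. If $\Gamma$ has no nonabelian free subgroup, then the quotient by this subgroup is locally finite, and it is finite if $\operatorname{char}K=0$.

\item[(Q6)] (Groves; see \cite[Theorem 1.6, \S4.2 and \S5]{Br}.) A finitely generated solvable group that is not virtually nilpotent has a finite-index subgroup with a homomorphism to $\Aff(K)=K\rtimes K^\times$, for some field $K$, whose image is not virtually nilpotent.

\item[(Q7)] (Siegel--Walfisz.) Uniformly for $j\le(\log x)^2$, the number of primes $p\le x$ with $p\equiv1\pmod j$ is $(1+o(1))x/(\varphi(j)\log x)$.

\item[(Q8)] (The upper bound sieve \cite[Theorem 5.7]{HR}.) Put $\psi(j)=j/\varphi(j)$. For distinct positive integers $i,j\le x$, the number of positive integers $r\le x$ with $ir+1$ and $jr+1$ both prime is
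\[
O\bigl(\psi(i)\psi(j)\psi(|i-j|)\,x/(\log x)^2\bigr).
\]
\end{enumerate}

We also use the elementary estimate $\sum_{j\le x}\psi(j)^3=O(x)$. It implies $\sum_{x<j\le2x}1/\varphi(j)=O(1)$, and hence $\sum_{j\le x}1/\varphi(j)=O(\log x)$.

\section{Short elements in commutator subgroups}

Let $\ell\ge1$. A normal subgroup of $G$ has \emph{type $(0,\ell)$} if it is the normal closure of a set of elements of length at most $\ell$. It has \emph{type $(h+1,\ell)$} if it equals $[D_1,D_2]$ with $D_1$ and $D_2$ of type $(h,\ell)$. Note that if $D$ has type $(h,\ell)$, then $D^{(s)}$ has type $(h+s,\ell)$.

\begin{lemma}\label{short}
Suppose $F_G$ is polynomially bounded. There is a constant $C$ such that, for all $h$ and $\ell$, every nontrivial subgroup $D$ of type $(h,\ell)$ contains a nontrivial element of length at most $C4^h(\ell+h)$.
\end{lemma}

\begin{proof}
Let $P$ be a quotient of $G$ with $|P|\le2^r$, and let $V\subseteq G$. The images in $P$ of the groups $\langle v^g:v\in V,\ |g|\le j\rangle$ increase with $j$. Once two consecutive images agree, that image is normal. Each strict increase at least doubles the order. So the elements $v^g$ with $v\in V$ and $|g|\le r$ generate the image of the normal closure of $V$.

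Fix an expression of $D$ as an iterated commutator. For each integer $r\ge0$ define $U_r(D)\subseteq D$ recursively. In type $(0,\ell)$, take the given normal generating set. Then put
\[
U_r([D_1,D_2])=\{[u,v^g]:u\in U_r(D_1),\ v\in U_r(D_2),\ |g|\le r\}.
\]
The maximal lengths satisfy $\ell_{j+1}\le4\ell_j+4r$. So the elements of $U_r(D)$ have length at most $4^h(\ell+2r)$.

We claim that if $|P|\le2^r$, then $U_r(D)$ normally generates the image $\overline D$ of $D$ in $P$. Assume this for $D_1$ and $D_2$, and work in $P$ modulo the normal closure of $U_r([D_1,D_2])$. By the first paragraph, each $u\in U_r(D_1)$ centralises $\overline D_2$. The centraliser of $\overline D_2$ is normal, so it contains $\overline D_1$. This proves the claim by induction.

By the claim and residual finiteness, some $U_r(D)$ contains an element $w\ne1$. Take $r$ minimal. If $r=0$ we are done. Otherwise the claim shows that $D$ dies in every quotient of order at most $2^{r-1}$. Choose $C_0$ and $\alpha$ with $F_G(n)\le C_0n^\alpha$ for all $n\ge1$. Then
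\[
2^{r-1}<F_G(|w|)\le C_0\bigl(4^h\ell(1+2r)\bigr)^\alpha .
\]
Hence $r=O(1+h+\log\ell)$, and $|w|\le4^h(\ell+2r)=O(4^h(\ell+h))$.
\end{proof}

\section{Quotients of bounded rank}

Call a finite group \emph{monolithic} if it has a unique minimal normal subgroup and this subgroup, the socle, is nonabelian. Such a group $Q$ satisfies $T^k\le Q\le\Aut(T^k)$, where $T^k$ is the socle and $T$ is nonabelian simple. The socle is perfect, so every iterated commutator of nontrivial normal subgroups of $Q$ contains it.

\begin{lemma}\label{rad}
If a normal subgroup $N$ of a finite group $P$ dies in every monolithic quotient of $P$, then $N$ is solvable.
\end{lemma}

\begin{proof}
Otherwise $P$ has a nonabelian chief factor $A/B$ with $A\le N$. Then $P/C_P(A/B)$ is monolithic, and its socle is the image of $A$.
\end{proof}

\begin{prop}\label{large}
Suppose that $F_G\preceq n^\alpha$ and that $G$ is not virtually solvable. Put $\varepsilon=1/(5\alpha)$. Then $G$ has arbitrarily large monolithic quotients $Q$ with $m(Q)\ge|Q|^\varepsilon$.
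\end{prop}

\begin{proof}
\emph{Step 1: the monolithic quotients of $G$ have unbounded order.}
Suppose not. The intersection $N$ of their kernels then has finite index in $G$. So $N$ is finitely generated, and has type $(0,\ell)$ for some $\ell$. By Lemma~\ref{rad}, its image in every finite quotient of $G$ is solvable.

Since $G$ is not virtually solvable, $N^{(h)}\ne1$ for all $h$. By Lemma~\ref{short}, $N^{(h)}$ survives in a quotient of $G$ of order $e^{O(h)}$. The image of $N$ in that quotient has derived length greater than $h$. By (Q1) this derived length is $O(\log h)$, a contradiction for large $h$.

\emph{Step 2: choice of $Q$.}
By Step 1 and (Q2), $m(Q)$ is unbounded on the monolithic quotients of $G$. Let $E=2^j$ be large. Among the monolithic quotients with $m(Q)>E$, choose one, $Q$, of \emph{least order}, and put $M=|Q|$. Then $M>E$.

Suppose for a contradiction that $m(Q)<M^\varepsilon$. Then $E<M^\varepsilon$. By (Q3) there is an $x\in G$ of length $O(M^\varepsilon)$ whose image in $Q$ has order greater than $E$. Here and below, implied constants do not depend on $E$.

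\emph{Step 3: a short element that dies in all smaller quotients.}
For $1\le e\le E$, let $N_e$ be the normal closure of $x^e$ in $G$. Let $D$ be the iterated commutator of $N_1,\dots,N_E$, bracketed along a complete binary tree. Then $D$ has type $(j,E|x|)$, and $D\le N_e$ for every $e$. Each $N_e$ survives in $Q$. So the image of $D$ contains the socle of $Q$, and $D^{(s)}\ne1$ for all $s$.

In a monolithic quotient of order less than $M$, the element $x$ has order at most $E$, by the choice of $Q$. So some $N_e$ dies there, and hence so does $D$. By Lemma~\ref{rad}, $D$ has solvable image in every quotient of $G$ of order less than $M$. By (Q1) there is an $s=O(\log\log M)$ such that $D^{(s)}$ dies in all those quotients.

Lemma~\ref{short} now gives a nontrivial $w\in D^{(s)}$ with
\[
|w|\le C4^{j+s}(E|x|+j+s)\le M^{4\varepsilon}(\log M)^{O(1)} .
\]
Therefore $M\le F_G(|w|)\le M^{4/5}(\log M)^{O(1)}$. This is false when $E$, and hence $M$, is large.
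\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}(i)]
Let $Q$ be a large quotient given by Proposition~\ref{large}, with socle $T^k$. Since $Q\le\Aut(T)\wr S_k$, we have
\begin{equation}\label{eq:order}
|T|^{\varepsilon k}\le m(Q)\le m(S_k)\cdot\min\{|\Aut T|,\ m(\Aut T)^k\}.
\end{equation}
Finite simple groups are $2$-generated, so $|\Aut T|\le|T|^2$. By Landau's theorem, $\log m(S_k)=o(k)$. So \eqref{eq:order} gives $\varepsilon k\le o(k)+2$, which bounds $k$ in terms of $\varepsilon$.

It follows that $|T|\to\infty$ as $|Q|\to\infty$. Also, \eqref{eq:order} gives $m(\Aut T)\ge c|T|^\varepsilon$, where $c>0$ depends only on $\varepsilon$. This excludes large alternating groups, again by Landau's theorem.

A classical simple group $T$ of rank $r$ over $\F_q$ is a section of $\GL_{2r+1}(q^2)$, so $m(T)\le q^{4r+2}$. It also satisfies $|\Out T|=O(r\log q)$ and $|T|\ge q^{r^2/2}$. Thus $cq^{\varepsilon r^2/2}\le q^{O(r)}$, which bounds $r$ in terms of $\varepsilon$. By the classification, every other large simple group is of Lie type and has rank at most $8$.
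\end{proof}

\section{Free subgroups}

The quotients just found may involve field automorphisms, so they do not directly give a linear representation of $G$. We instead obtain a representation of a normal subgroup, which need not be finitely generated.

\begin{proof}[Proof of Theorem~\ref{A}(ii)]
Suppose that $G$ has no nonabelian free subgroup. Take quotients $Q_i$ as in part (i), and a simple factor $T_i$ of the socle of each, with $|T_i|\to\infty$. Realise $T_i$ in $\GL_c(K_i)$ as in (Q4), where $K_i=\overline{\F}_{p_i}$.

\emph{Step 1: semilinear actions.}
The elements of $G$ that normalise $T_i$ and act on it through $T_i\langle\sigma\rangle$ form a subgroup whose index is bounded independently of $i$. Since $G$ is finitely generated, a single finite-index normal subgroup $H$ lies in all these subgroups. Discard the $i$ with $|T_i|\le[G:H]$. Then the image of $H$ in $Q_i$ contains $T_i$, and we obtain homomorphisms
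\[
\theta_i:H\to T_i\langle\sigma\rangle\le\Aut T_i
\]
whose images contain $T_i$. Put $N=[H,H]$, so that $\theta_i(N)=T_i$. From now on, lengths refer to a finite symmetric generating set of $H$.

The $K_i$-span of $T_i$ is a matrix algebra. Let $A_i$ be its quotient by its Jacobson radical. The kernel of $T_i\to A_i^\times$ is nilpotent, hence trivial, so we regard $T_i$ as a spanning subset of $A_i$.

For $h\in H$, the automorphism $\theta_i(y)\mapsto\theta_i(y^h)$ of $T_i$ is a conjugation composed with a power of $\sigma$. It therefore extends to a semilinear ring automorphism $\hat h$ of $A_i$.

The algebra $A_i$ is a product of full matrix algebras over $K_i$, and has dimension at most $c^2$. Realise it as the corresponding block diagonal subalgebra of $M_d(K_i)$. After passing to a subsequence, $d$ is independent of $i$. The trace form $(u,v)\mapsto\operatorname{tr}(uv)$ is nondegenerate on $A_i$. Put $b=d^2$.

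\emph{Step 2: boundedly many conjugates span.}
For $y\in N$, write $Y_j=\langle y^h:h\in H,\ |h|\le j\rangle$. We claim that
\begin{equation}\label{eq:span}
\theta_i(y)\ne1\quad\Longrightarrow\quad\theta_i(Y_b)\text{ spans }A_i .
\end{equation}
The spans of the groups $\theta_i(Y_j)$ form an increasing chain of subalgebras of dimension at most $b$. So the $j$th and $(j+1)$st agree for some $j\le b$. This subalgebra is preserved by $\hat s$ for every generator $s$ of $H$. It therefore contains every $\theta_i(y^h)$. These elements generate the finite simple group $T_i$, which proves \eqref{eq:span}.

\emph{Step 3: a limit representation.}
Fix a nonprincipal ultrafilter on the indices $i$. The phrase ``almost all'' refers to this ultrafilter. Let $K$ be the ultraproduct of the fields $K_i$. The maps $\theta_i$ define $\theta:N\to\GL_d(K)$, and $\theta(y)=1$ if and only if $\theta_i(y)=1$ for almost all $i$. The kernel of $\theta$ is normal in $H$, so $H$ acts by automorphisms on $\Gamma=\theta(N)$.

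Suppose that the largest solvable normal subgroup of $\Gamma$ is nontrivial. The last nontrivial term of its derived series is abelian and $H$-invariant. Take $\theta(y)\ne1$ in that term. Then $\theta(y)$ centralises the finitely generated group $\theta(Y_b)$. So for almost all $i$, the element $\theta_i(y)$ is nontrivial and centralises $\theta_i(Y_b)$. By \eqref{eq:span} it is central in $T_i$, which is impossible.

The group $\Gamma$ has no nonabelian free subgroup, since such a subgroup would lift to $N$. By (Q5), $\Gamma$ is therefore locally finite, and it is finite if $\operatorname{char}K=0$.

\emph{Step 4: the groups $T_i$ are bounded.}
Each $\theta_i(H)$ is nonabelian. So one of the finitely many commutators of generators of $H$, say $y$, has $\theta(y)\ne1$. Form the groups $Y_j$ from this $y$. Each $\theta(Y_j)$ is finite, so $Y_j\cap\ker\theta$ is finitely generated. Hence, for each fixed $j$,
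\begin{equation}\label{eq:div}
|\theta_i(Y_j)|\text{ divides }|\theta(Y_j)|\text{ for almost all }i.
\end{equation}

Suppose $\operatorname{char}K=0$. Since $\Gamma$ is finite, $\theta(Y_j)=\theta(Y_{j+1})$ for some $j$. This equality is expressed by finitely many equations, so $\theta_i(Y_j)=\theta_i(Y_{j+1})$ for almost all $i$. Then $\theta_i(Y_j)$ is a nontrivial subgroup of $T_i$ that is normal in $\theta_i(H)$, so it equals $T_i$. By \eqref{eq:div}, $|T_i|\le|\Gamma|$ for almost all $i$, a contradiction.

Suppose $\operatorname{char}K=p>0$. Then $K_i=\overline{\F}_p$ for almost all $i$. Let $e=|\theta(Y_{b+1})|$, and let $\F\subset\overline{\F}_p$ be the finite field generated by the $e$th roots of unity. By \eqref{eq:div}, for almost all $i$ every element of $\theta_i(Y_{b+1})$ has trace in $\F$.

By \eqref{eq:span}, we can choose a basis $u_1,u_2,\dots$ of $A_i$ inside $\theta_i(Y_b)$. If $v=\sum_\mu c_\mu u_\mu$ lies in $\theta_i(Y_{b+1})$, then
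\[
\sum_\mu c_\mu\operatorname{tr}(u_\mu u_\nu)=\operatorname{tr}(vu_\nu)\qquad\text{for all }\nu .
\]
This is a nonsingular linear system over $\F$, so all $c_\mu$ lie in $\F$. Hence $\Lambda=\sum_\mu\F u_\mu$ is the $\F$-span both of $\theta_i(Y_b)$ and of $\theta_i(Y_{b+1})$. In particular it is a ring.

Every automorphism of $\overline{\F}_p$ preserves $\F$, so $\hat s(\Lambda)\subseteq\Lambda$ for each generator $s$ of $H$. As in Step 2, it follows that $T_i\subseteq\Lambda$. Thus $|T_i|\le|\F|^b$ for almost all $i$, again a contradiction.
\end{proof}

\section{The group $\Z\wr\Z$}\label{sec:W}

Let $R=\Z[X,X^{-1}]$. Write $W=R\rtimes\langle t\rangle$, where $t$ acts as multiplication by $X$. We generate $W$ by $t$ and $1\in R$, and write $\|f\|$ for the word length of $f\in R$.

A polynomial of degree less than $n$ with coefficients in $\{0,\pm1\}$ has $\|f\|\le3n$. Conversely, if $\|f\|\le n$, then the exponents of $f$ lie in $[-n,n]$, and the absolute values of its coefficients sum to at most $n$.

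For an ideal $J$ of finite index in $R$, let $r(J)$ be the multiplicative order of $X$ in $R/J$. Call $J$ \emph{$M$-small} if $|R/J|\cdot r(J)\le M$.

\begin{lemma}\label{small}
The $M$-small ideals are exactly the intersections with $R$ of the normal subgroups of index at most $M$ in $W$.
\end{lemma}

\begin{proof}
An $M$-small ideal $J$ arises from the quotient $(R/J)\rtimes\Z/r(J)\Z$. Conversely, the image of $R$ in a finite quotient $P$ of $W$ is an abelian normal subgroup $R/J$. Let $i$ be its index. The image of $t^i$ lies in $R/J$, so it acts trivially on $R/J$. Hence $r(J)\le i$, and $|R/J|\,r(J)\le|P|$.
\end{proof}

\begin{lemma}\label{count}
Let $M$ be large.
\begin{enumerate}
\item[(a)] Some nonzero polynomial with coefficients in $\{0,\pm1\}$ and degree $O(M\log\log M)$ lies in every $M$-small ideal.
\item[(b)] Fix $0\ne g\in\Z[X]$. Some nonzero polynomial with coefficients in $\{0,\pm1\}$ and degree $O_g(M^{2/3})$ lies in every $M$-small ideal that contains $g$.
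\end{enumerate}
\end{lemma}

\begin{proof}
A finite commutative ring is a product of local rings, and an ideal containing an $M$-small ideal is $M$-small. So we need only consider ideals $J$ with $R/J$ local.

For $n\le M^2$, let $\mathcal P_n$ be the set of the $2^n$ polynomials of degree less than $n$ with coefficients in $\{0,1\}$. Define the \emph{cost} of an ideal $I$ as the logarithm of the size of the image of $\mathcal P_n$ in $R/I$.

We shall find a family of ideals such that each relevant $J$ contains a member of the family. Its total cost will be $O(M\log\log M)$ in (a) and $O_g(M^{2/3})$ in (b), uniformly in $n\le M^2$. We then choose $n$ so that $n\log2$ just exceeds this bound. Two elements of $\mathcal P_n$ agree modulo every ideal in the family, and their difference is the required polynomial.

We first record a crude bound. A maximal ideal of finite index has the form $\mathfrak m=(p,\pi)$, where $\pi$ is monic and irreducible modulo the prime $p$. Suppose that $R/J$ is local with maximal ideal $\mathfrak m/J$, and that $|R/J|\le M$. Put $\kappa=\lfloor\log_2M\rfloor$. Then $J\supseteq\mathfrak m^\kappa$. Since $\mathfrak m$ has two generators, $|R/\mathfrak m^\kappa|\le|R/\mathfrak m|^{\kappa^2}$. So $\mathfrak m^\kappa$ has cost $O(\log^3M)$.

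\smallskip
(a) Put $\rho=\sqrt{M/\log M}$ and $Y=M/\rho=\sqrt{M\log M}$. There are three kinds of ideal $J$.

\emph{Ideals with $r(J)\le\rho$.} Use the ideals $(X^r-1)$ for $r\le\rho$. Each has cost at most $r\log(n+1)$. The total is $O(M)$.

\emph{Ideals with $r=r(J)>\rho$ and $R/J=\F_p$, $p$ prime.} Use $J$ itself, at cost at most $\log p$. Write $p-1=jr$. Then $jr^2<M$, so
\[
j<\log M,\qquad r\le\sqrt{M/j},\qquad p\le1+\sqrt{jM}.
\]
Given $j$ and $p$, there are at most $\varphi(r)\le\sqrt{M/j}$ such ideals. By (Q7), the total cost is at most
\[
\sum_{j<\log M}\sqrt{M/j}\sum_{\substack{p\le1+\sqrt{jM}\\ p\equiv1\ (\mathrm{mod}\ j)}}\log p
=O\Bigl(\sum_{j<\log M}\frac{M}{\varphi(j)}\Bigr)=O(M\log\log M).
\]

\emph{The remaining ideals.} Here $|R/J|=p^s\le Y$ with $s\ge2$, so $p\le\sqrt Y$. For each $p$, there are at most $2Y$ monic polynomials $\pi$ over $\F_p$ with $p^{\deg\pi}\le Y$. Use the corresponding ideals $\mathfrak m^\kappa$. Their total cost is $O(Y^{3/2}\log^3M)=o(M)$.

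\smallskip
(b) Let $g$ have degree $\delta$ and leading coefficient $\beta$.

\emph{Ideals with $r(J)\le M^{1/3}$.} Use the ideals $(g,X^r-1)$ for $r\le M^{1/3}$. To bound the cost, first reduce an element of $\mathcal P_n$ modulo $X^r-1$. This gives a polynomial of degree less than $r$ with coefficients in $[0,n]$. Working down from the top degree, subtract integer multiples of the polynomials $X^ig$ until all coefficients in degrees at least $\delta$ lie in $[0,|\beta|)$. There are at most $r$ steps, so the other coefficients, at most $\delta$ in number, have absolute value at most $nC_g^r$. The cost is therefore $O_g(r+\log M)$. The total over $r$ is $O_g(M^{2/3})$.

\emph{Ideals with $r(J)>M^{1/3}$.} These have $|R/J|\le M^{2/3}$. We claim that $O_g(y/\log y)$ maximal ideals of index at most $y$ contain $g$. A prime $p$ with $g\not\equiv0\pmod p$ lies in at most $\delta$ of them. Each of the finitely many other primes lies in at most $\sum_{p^e\le y}p^e/e=O_p(y/\log y)$ of them. The claim follows from Chebyshev's bound.

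If $J$ is maximal, use $J$ itself. By the claim, the total cost is $O_g(M^{2/3})$. Otherwise $|R/\mathfrak m|\le|R/J|^{1/2}\le M^{1/3}$, and we use $\mathfrak m^\kappa$. These ideals have total cost $O_g(M^{1/3}\log^3M)$.
\end{proof}

\begin{lemma}\label{primes}
There is a $c>0$ with the following property. For every large integer $x$, there are at least $cx$ integers $r\in(x,2x]$ for which at least two of the numbers $jr+1$, $1\le j\le4\log x$, are prime.
\end{lemma}

\begin{proof}
Let $\nu(r)$ be the number of such primes. All sums are over $x<r\le2x$. By (Q7), each $j$ contributes $(1+o(1))\psi(j)x/\log x$ to $\sum\nu(r)$. So $\sum\nu(r)\ge3x$, and hence $\sum_{\nu(r)\ge2}\nu(r)\ge2x$.

By (Q8) and the inequality $uvw\le u^3+v^3+w^3$,
\[
\sum_{\nu(r)\ge2}\nu(r)^2\le2\sum\nu(r)(\nu(r)-1)
=O\Bigl(\frac{x}{(\log x)^2}\sum_{\substack{i,j\le4\log x\\ i\ne j}}\psi(i)\psi(j)\psi(|i-j|)\Bigr)=O(x).
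\]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{prop}\label{wreath}
We have $n/\log\log n\preceq F_W\preceq n\log n$.
\end{prop}

\begin{proof}
Lemmas~\ref{small} and~\ref{count}(a) give a nontrivial element of length $O(M\log\log M)$ that dies in every quotient of order at most $M$. This proves the lower bound.

An element of length at most $n$ outside $R$ survives in the quotient $\Z/(n+1)\Z$ of $W/R$. So let $0\ne f\in R$ with $\|f\|\le n$. For an integer $x$, let $\mathcal B$ be the set of $r\in(x,2x]$ such that the cyclotomic polynomial $\Phi_r$ divides $f$. Then $\sum_{r\in\mathcal B}\varphi(r)\le2n$, so
\[
|\mathcal B|^2\le\sum_{r\in\mathcal B}\varphi(r)\sum_{x<r\le2x}\frac1{\varphi(r)}=O(n).
\]
Take $x=\lceil C\sqrt n\,\rceil$, where $C\ge1$ is a large constant. Lemma~\ref{primes} gives an $r\in(x,2x]\setminus\mathcal B$ and distinct primes $p_1,p_2\equiv1\pmod r$ of size $O(r\log n)$.

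Suppose that $f$ vanishes at every element of order $r$ in both $\F_{p_1}^\times$ and $\F_{p_2}^\times$. Then $\Phi_r$ divides $f$ modulo $p_1$ and modulo $p_2$. So $f(e^{2\pi i/r})/(p_1p_2)$ is an algebraic integer. It is nonzero because $r\notin\mathcal B$. But all its conjugates have absolute value at most $n/(p_1p_2)<1$, which is impossible.

Hence $f\notin(p,X-\zeta)$ for some $p\in\{p_1,p_2\}$ and some $\zeta$ of order $r$ modulo $p$. By Lemma~\ref{small}, $f$ survives in a quotient of order at most $pr=O(n\log n)$.
\end{proof}

\section{Solvable groups and the proof of Theorem~\ref{B}}

Lower bounds for residual finiteness growth do not in general pass from a quotient to the whole group. The next proposition makes this passage in the case we need.

\begin{prop}\label{lift}
Let $G$ be solvable, with $F_G$ polynomially bounded. Let $G_1\le G$, and let $\tau:G_1\to\Aff(K)$ be a homomorphism whose image contains a nontrivial translation. Let $t\in G_1$ be such that the linear part $\lambda\in K^\times$ of $\tau(t)$ has infinite order. Then there are an ideal $I\subseteq R$ and a constant $C$ such that:
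\begin{enumerate}
\item[(i)] a subgroup of $G$ maps onto $W/I=(R/I)\rtimes\Z$;
\item[(ii)] if $f\in R$ lies in every $M$-small ideal containing $I$, and $f(\lambda)\ne0$, then $F_G(C\|f\|)>M$.
\end{enumerate}
\end{prop}

\begin{proof}
For $a\in G_1$, put $N_a=\langle t^jat^{-j}:j\in\Z\rangle$. Among all $a$ for which $\tau(a)$ is a nontrivial translation, choose one for which $N=N_a$ has the least derived length, say $s\ge1$. Put $H=\langle a,t\rangle$.

The group $\tau(N)$ consists of translations and $\lambda$ has infinite order, so $H=N\rtimes\langle t\rangle$. The abelianisation $N/N'$ is a cyclic $R$-module generated by $a$. Write it as $R/I$. Then $H/N'\cong W/I$, which proves (i).

Let $f$ be as in (ii). Evaluate at $(a,t)$ a shortest word representing $f$ in $W$. This gives an element $x\in N$ of length at most $\|f\|$ in $H$, with image $f+I$ in $N/N'$. If $\tau(a)$ is translation by $b\ne0$, then $\tau(x)$ is translation by $f(\lambda)b\ne0$.

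Let $D$ be the normal closure of $x$ in $H$. It contains $N_x$, so the choice of $a$ gives $D^{(s-1)}\ne1$.

Now let $P$ be a quotient of $H$ of order at most $M$, and use bars for images in $P$. The group $P/\overline N{}'$ is a quotient of $W/I$ of order at most $M$. By Lemma~\ref{small}, $f$ dies in it. Thus $\overline D\le\overline N{}'$, and
\[
\overline D{}^{(s-1)}\le\overline N{}^{(s)}=1 .
\]

Since $F_H\preceq F_G$, Lemma~\ref{short} applies to $H$. The subgroup $D^{(s-1)}$ has type $(s-1,\|f\|)$, so it contains a nontrivial element of length $O(\|f\|)$. The implied constant is independent of $f$ and $M$. This element dies in every quotient of $H$ of order at most $M$, and hence in every such quotient of $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The bounds on $F_W$ are Proposition~\ref{wreath}.

If $G$ is not virtually solvable, it contains a free group of rank two, by Theorem~\ref{A}. Then (i) follows from \eqref{eq:free} and $F_W\preceq n\log n$. Part (ii) holds because this free group maps onto $W$.

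Otherwise we may pass to a finite-index subgroup and assume that $G$ is solvable.

\emph{Case 1: some subgroup $G_1$ maps onto $W$.}
Embed $W$ in $\Aff(\mathbb Q(X))$ in the natural way, and apply Proposition~\ref{lift} with $\lambda=X$. Given $n$, put $M=F_W(n)-1$. Some nontrivial $w\in W$ of length at most $n$ dies in all quotients of $W$ of order at most $M$.

If $w\in R$, let $f=w$. Otherwise let $f$ be the commutator of $w$ with the generator $1\in R$. In both cases $0\ne f\in R$ and $\|f\|\le2n+2$. By Lemma~\ref{small}, $f$ lies in every $M$-small ideal. Hence $F_G(C(2n+2))\ge F_W(n)$, which proves (i). There is nothing to prove for (ii).

\emph{Case 2: no subgroup maps onto $W$.}
Take $\tau:G_1\to\Aff(K)$ from (Q6). Its image is nonabelian, so it contains a nontrivial translation. The image is also finitely generated and not virtually abelian, so some $\tau(t)$ has linear part $\lambda$ of infinite order.

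We may arrange that no nonzero polynomial with coefficients in $\{0,\pm1\}$ vanishes at $\lambda$. This is automatic if $\lambda$ is transcendental over the prime field. Otherwise $\lambda$ is an algebraic number that is not a root of unity. By Kronecker's theorem, $|\lambda|_v>1$ for some absolute value $v$ on $\mathbb Q(\lambda)$. Replace $t$ by a power so that $|\lambda|_v\ge2$. The leading term of such a polynomial then dominates the sum of the others.

Apply Proposition~\ref{lift}. By its part (i), the ideal $I$ is nonzero, so it contains some $0\ne g\in\Z[X]$. For every large $M$, Lemma~\ref{count}(b) provides an $f$ with $\|f\|=O(M^{2/3})$ to which its part (ii) applies. Hence $F_G\succeq n^{3/2}\succeq F_W$.
\end{proof}

\section{Proof of Theorem~\ref{D}}

Let $\Gamma=\SL_2(\mathcal O_L)$. The upper bound $F_\Gamma\preceq n^3$ is \cite[Theorem 0.1]{B10}. The hypothesis says that $L$ has at least two archimedean places. Put $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. We use two known consequences of the hypothesis.

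First, $\Gamma$ is an irreducible lattice in a semisimple group of rank at least two. By Lubotzky--Mozes--Raghunathan \cite[Theorem A]{LMR}, it is undistorted in that group, so $|u^N|=O(\log N)$.

Second, by Serre \cite{Se}, the congruence kernel of $\Gamma$ is finite, of order $c$ say. So every finite quotient $Q$ of $\Gamma$ has a normal subgroup $Z$, of order dividing $c$, such that $\Gamma\to Q/Z$ kills a principal congruence subgroup.

For $n\ge5$, put $A=\operatorname{lcm}(1,\dots,n)^6$. By Chebyshev's bound, $|u^{cA}|=O(n)$. Suppose that $u^{cA}$ survives in a finite quotient $Q$. Then $u^A$ survives in $Q/Z$. The restriction of $\Gamma\to Q/Z$ to $\SL_2(\Z)$ factors through a finite product $\prod_p\SL_2(\Z/p^{e_p}\Z)$. So for some prime $p$, the image $v\in Q/Z$ of the $p$-component of $u$ satisfies $v^A\ne1$.

If $p\le n$, the order of $v$ is a power of $p$ that does not divide $A$. The largest power of $p$ that is at most $n$ exceeds $\sqrt n$. So the $p$-part of $A$ exceeds $n^3$, and $|Q|>n^3$.

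If $p>n$, the group $\SL_2(\Z/p^{e_p}\Z)$ is perfect, and its only nonabelian composition factor is $\PSL_2(\F_p)$. Its image in $Q/Z$ is nontrivial, so $|Q|\ge p(p^2-1)/2>n^3/2$.

In both cases $|Q|>n^3/2$. Hence $F_\Gamma\succeq n^3$. \qed

\begin{thebibliography}{99}
\small
\bibitem{B10} K. Bou-Rabee, \emph{Quantifying residual finiteness}, J. Algebra 323 (2010), 729--737; arXiv:0807.0862.
\bibitem{B11} K. Bou-Rabee, \emph{Approximating a group by its solvable quotients}, New York J. Math. 17 (2011); arXiv:1102.4030.
\bibitem{BCT} K. Bou-Rabee, J. Chen and A. Timashova, \emph{Residual finiteness growths of lamplighter groups}, arXiv:1909.03535.
\bibitem{BK} K. Bou-Rabee and T. Kaletha, \emph{Quantifying residual finiteness of arithmetic groups}, Compos. Math. 148 (2012); arXiv:1008.3579.
\bibitem{BM11} K. Bou-Rabee and D. B. McReynolds, \emph{Asymptotic growth and least common multiples in groups}, Bull. Lond. Math. Soc. 43 (2011), 1059--1068.
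\bibitem{BM15} K. Bou-Rabee and D. B. McReynolds, \emph{Extremal behavior of divisibility functions}, Geom. Dedicata 175 (2015).
\bibitem{BrT} H. Bradford and A. Thom, \emph{Short laws for finite groups and residual finiteness growth}, Trans. Amer. Math. Soc. 371 (2019), 6447--6462.
\bibitem{Br} E. Breuillard, \emph{On uniform exponential growth for solvable groups}, Pure Appl. Math. Q. 3 (2007); arXiv:math/0602076.
\bibitem{BT} E. Breuillard and M. Tointon, \emph{Nilprogressions and groups with moderate growth}, Adv. Math. 289 (2016); arXiv:1506.00886.
\bibitem{DFP} J. Der\'e, M. Ferov and M. Pengitore, \emph{Survey on effective separability}, arXiv:2201.13327.
\bibitem{DM1} J. Der\'e and J. Matthys, \emph{Residual finiteness growth in two-step nilpotent groups}, arXiv:2505.21090.
\bibitem{DM2} J. Der\'e and J. Matthys, \emph{Residual finiteness growth in minimax groups}, arXiv:2510.21387.
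\bibitem{DMV} J. Der\'e, J. Matthys and L. Vandeputte, \emph{Residual finiteness growth in virtually nilpotent groups}, arXiv:2512.16585.
\bibitem{Gl} S. P. Glasby, \emph{The composition and derived lengths of a soluble group}, J. Algebra 120 (1989).
\bibitem{GLS} D. Gorenstein, R. Lyons and R. Solomon, \emph{The Classification of the Finite Simple Groups, Number 3}, Amer. Math. Soc., 1998.
\bibitem{HR} H. Halberstam and H.-E. Richert, \emph{Sieve Methods}, Academic Press, 1974.
\bibitem{LMR} A. Lubotzky, S. Mozes and M. S. Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES 91 (2000).
\bibitem{Se} J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. 92 (1970).
\bibitem{Th} A. Thom, \emph{About the length of laws for finite groups}, Israel J. Math. 219 (2017).
\bibitem{Ti} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972).
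\bibitem{VL} M. Vaughan-Lee, \emph{The Restricted Burnside Problem}, 2nd ed., Oxford Univ. Press, 1993.
\bibitem{We} B. A. F. Wehrfritz, \emph{Infinite Linear Groups}, Springer, 1973.
\end{thebibliography}

\end{document}
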